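\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\nf}{\mathrm{nf}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\word}{\mathrm{wd}}
\newcommand{\src}{\mathrm{src}}
\newcommand{\ch}[1]{\mathsf{#1}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\cut}[1]{\lfloor #1\rfloor}
\newcommand{\eps}{\varepsilon}
\newcommand{\case}[1]{\par\smallskip\noindent\textbf{Case: #1.}\ }

\title{The Complexity of Higher-Order Matching\\ at Orders Four and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Systems that represent programs, formulas and proofs by $\lambda$-terms must
often determine whether a given expression is an instance of a schematic one.
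For simply typed terms modulo $\beta\eta$-conversion, this is the higher-order
matching problem. Its difficulty depends on the order of the unknowns, and its
complexity is known exactly up to order three.

This paper settles the remaining orders. We show that fourth-order matching is
NEXPTIME-complete, which closes an exponential gap between the known bounds.
We then show that fifth-order matching is undecidable, so that four is exactly
the last decidable order. The second result needs only one base type and holds
for $\beta$-conversion as well. It is incompatible with the decidability
theorem published by Stirling in 2009.

In both proofs, an unknown
canonical term is analysed through its head, in a context assembled from blocks
of a few known forms.
\end{abstract}

\section{Introduction}

Typed $\lambda$-calculi are widely used to represent syntax with binding. To
apply a lemma, an inference rule or a rewrite rule in such a setting, one must
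find values for its schematic variables that turn it into the expression at
hand. It is therefore of interest to know when these values can be found
mechanically, and at what cost.

\subsection{Matching and the Order of Unknowns}

A matching problem is an equation between simply typed terms in which only the
left side contains unknowns. For example, the equations
\[
X\,(\lambda k\,u.\,k\,u)=f\,c,\qquad X\,(\lambda k\,u.\,k\,(k\,u))=f\,(f\,c)
\]
have the common solution $\lambda x.\,x\,(\lambda z.\,f\,z)\,c$. The base type
has order one, so the unknown here has order four. At this order the variables
that a solution binds in the arguments of $x$, such as $z$, have base type. At
order five they may be functions. This difference will turn out to separate
the decidable cases from the undecidable ones.

\subsection{Existing Results about Matching}

Huet asked whether matching is decidable and showed that it is at order
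two~\cite{Hue76}. Dowek~\cite{Dow94} and Padovani~\cite{Pad00} did the same for
orders three and four. The problem is NP-complete at orders two and
three~\cite{CJ97,Wie99}. At order four, Wierzbicki proved
NEXPTIME-hardness~\cite{Wie99}, while the tree automata of Comon and Jurski
give an upper bound of 2-NEXPTIME~\cite{CJ97}. This gap is recorded in
Problem~94 of the RTA list~\cite{RTA}.

Schubert decided a restricted case at order five~\cite{Sch97}. Stirling
published a proof of decidability at all orders for a single base
type~\cite{Sti09}, and Problem~21 of the TLCA list asks about several base
types~\cite{TLCA}. Matching modulo $\beta$ alone is
undecidable~\cite{Loa03}, and a recent mechanized proof of this uses an
unknown of order six~\cite{Dud26}.

\subsection{The Approach Developed in this Paper}

Southern's thesis~\cite{Sou21} develops a logic for reasoning about LF. Its
quantifiers range over canonical terms that are constrained only by
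\emph{arity types}, which are simple types over one base type. Finer properties
of these terms are stated separately, as assumptions. An assumption is
exploited by asking what the head of the term can be. The question has finitely
many kinds of answer because contexts are built from blocks of prescribed
forms, and so it can drive an induction.

The thesis does not consider the decidability of matching, but its case analysis
resembles ours. We treat a solution as an arity typed canonical term, and the
equations as the assumptions about it. At order four, the analysis of heads
shows that every solution can be rebuilt from steps that either distinguish
some equations or divide up the right-hand sides. This bounds its size. At
order five, we choose equations under which the same analysis forces every
solution to describe a tiling of a rectangle.

\subsection{The Contributions of this Paper}

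We make two contributions. The first is that fourth-order matching is
NEXPTIME-complete (Theorem~\ref{th:four}), with no restriction on the orders
of constants. The second is that fifth-order matching is undecidable
(Theorem~\ref{th:five}). It remains so for systems with one unknown whose
right-hand sides are all $c$ or $f\,c$. The same systems show that
$\beta$-matching is undecidable at order five, and they answer the TLCA
problem in the negative at that order. We discuss the conflict
with~\cite{Sti09} in Section~\ref{sec:comp}.

\subsection{Overview of the Paper}

Section~\ref{sec:terms} fixes terminology and Section~\ref{sec:four} treats
order four. Section~\ref{sec:tests} introduces a class of fifth-order equations
and explains what they observe. Section~\ref{sec:tilings} uses these equations
to encode tilings. Section~\ref{sec:comp} relates the results to earlier work,
and Section~\ref{sec:concl} concludes.

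\section{Canonical Terms and Matching Problems}\label{sec:terms}

Types are formed from the base type $o$ using $\to$. The order of $o$ is $1$,
and the order of $\alpha_1\to\cdots\to\alpha_k\to o$ exceeds by one the largest
order of an $\alpha_i$. Constants of every type are available. A term is
\emph{closed} if it has no free variables, and \emph{canonical} if it is
$\beta$-normal and $\eta$-long. Each term $M$ has a unique canonical form
$\nf(M)$. A canonical term of type $o$ has the form $h\,M_1\ldots M_k$, where
the \emph{head} $h$ is a variable or a constant. We write $|M|$ for the number
of head occurrences in a canonical term $M$. Substitution avoids capture, and
bound variables are taken to be distinct from each other and from free ones.

\begin{definition}[Matching Problems]
A \emph{matching problem} is an equation $M=N$ between canonical terms of the
same type, with $N$ closed. Its \emph{unknowns} are the free variables of $M$,
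and its \emph{order} is the largest order of their types. A \emph{solution} is
a substitution $\theta$ of closed terms for the unknowns such that
$\nf(M\theta)=N$. The size of a problem includes the types of its constants
and variables.
\end{definition}

Canonical inputs are needed for questions of complexity, since conversion of
arbitrary terms is already non-elementary~\cite{Sta79}. A finite set of
equations $M_i=N_i$ is equivalent to the single equation
$g\,M_1\ldots M_k=g\,N_1\ldots N_k$ of type $o$, where $g$ is a constant.

\begin{definition}[Interpolation Systems]
An \emph{interpolation system} is a finite family of equations
\[
X\,M_{e,1}\ldots M_{e,m}=N_e\qquad(e\in E)
\]
of type $o$, where the $M_{e,i}$ and $N_e$ are canonical and do not contain
$X$. Their free variables are called \emph{parameters}. A solution is a closed
term $t$ such that $\nf(t\,M_{e,1}\ldots M_{e,m})=N_e$ for every $e$.
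\end{definition}

Abstracting the parameters on both sides turns an interpolation system into a
matching problem with the same unknown and the same solutions.

\section{Fourth-Order Matching}\label{sec:four}

The first two subsections show that a solvable interpolation system of order at
most four has a solution of polynomial size. The third reduces a general
problem to exponentially many interpolation equations.

\subsection{The Structure of Solutions}

Fix an interpolation system of order at most four. A canonical solution has the
form $\lambda x_1\ldots x_m.\,s_0$, where each $x_i$ has order at most three.
The arguments of an $x_i$ thus bind only variables of type $o$. We call these
\emph{jump} variables. Constants, and all variables other than the $x_i$ and
the jump variables, are called \emph{rigid}.

\begin{definition}[Nodes and Weights]
A \emph{node} is a canonical term $s$ of type $o$ over these symbols. It is a
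\emph{jump}, a \emph{call} or a \emph{rigid node} according to whether its head
is a jump variable, an $x_i$ or a rigid symbol. If
$s=h\,(\lambda\bar z_1.s_1)\ldots(\lambda\bar z_p.s_p)$, then the $s_j$ are
its \emph{children}.

The \emph{value} of $s$ at $e\in E$ is
$s^e=\nf(s[M_{e,1}/x_1,\ldots,M_{e,m}/x_m])$. The \emph{weight} $w_e(s)$ is
the number of head occurrences in $s^e$ that are not jump variables. For
$I\subseteq E$ we put $w_I(s)=\sum_{e\in I}w_e(s)$, and we write
$s\equiv_I s'$ if the values of $s$ and $s'$ agree at every $e\in I$.
\end{definition}

Note that $w_e(s)=0$ exactly when $s^e$ is a jump variable. Now let $s$ be a
call with head $x_i$, and let $M_{e,i}=\lambda k_1\ldots k_p.\,F$. By a
\emph{position} we mean an occurrence of a subterm of type $o$ in $F$.
Substitution at type $o$ creates no redexes, so $s^e=\val(F)$, where
\begin{align*}
\val(h\,(\lambda\bar y_1.Q_1)\ldots(\lambda\bar y_q.Q_q))
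 &=h\,(\lambda\bar y_1.\val(Q_1))\ldots(\lambda\bar y_q.\val(Q_q))
 &&\text{if $h$ is no $k_j$,}\\
\val(k_j\,Q_1\ldots Q_q)&=s_j^e[\val(Q_1)/z_{j,1},\ldots,\val(Q_q)/z_{j,q}].
\end{align*}
We call positions of the first kind rigid.

\begin{definition}[Reached Positions and Used Children]
The position $F$ is \emph{reached}. Below a reached rigid position, every $Q_l$
is reached. Below a reached position $k_j\,Q_1\ldots Q_q$, the position $Q_l$
is reached if $z_{j,l}$ occurs in $s_j^e$. The child $s_j$ is \emph{used} at
$e$ if some reached position has head $k_j$. All children of a rigid node count
as used. We write $I_j$ for the set of $e\in I$ at which $s_j$ is used.
\end{definition}

\begin{lemma}\label{lem:used}
Let $s$ be a call. Suppose that at $e$ there are $r$ reached rigid positions,
and $m_j$ reached positions with head $k_j$.
\begin{enumerate}
\item $w_e(s)\ge r+\sum_j m_j\,w_e(s_j)$.
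\item If $s_j$ is used at $e$, then each jump variable that is free in
$\lambda\bar z_j.s_j^e$ occurs in $s^e$.
\item For a reached position $Q$, the term $\val(Q)$ depends only on those
$s_j^e$ for which $k_j$ heads a reached position within $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use induction on positions and the two equations for $\val$. Each reached rigid
position contributes at least one copy of its head to $\val(F)$. Each reached
position with head $k_j$ contributes at least one copy of $s_j^e$, with terms
substituted for $\bar z_j$. These contributions are disjoint, and the values of
the other positions are discarded.
\end{proof}

In particular $\sum_j w_{I_j}(s_j)\le w_I(s)$ for every call, and the same
clearly holds for every rigid node.

\subsection{Small Solutions for Interpolation Systems}

\begin{definition}[Probes and Separability]
A \emph{probe} is a call
$x_i\,(\lambda\bar z_1.y_1)\ldots(\lambda\bar z_p.y_p)$ in which each $y_j$ is
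either one of the variables $\bar z_j$ or a fresh jump variable $u_j$. A
nonempty set $I\subseteq E$ is \emph{separable} if there is a probe whose
values on $I$ all lie in $\{u_1,\ldots,u_p\}$ and are not all equal. Otherwise
it is \emph{inseparable}.
\end{definition}

The next lemma says that no node of weight zero distinguishes more than the
probes do.

\begin{lemma}\label{lem:zero}
If $I$ is inseparable and $w_I(s)=0$, then $s^e$ is the same jump variable for
all $e\in I$.
\end{lemma}

\begin{proof}
We use induction on $s$. The claim is trivial for a jump, and a rigid node has
positive weight. So let $s$ be a call. Let $J$ be the set of those $j$ for
which $s_j^e$ is one and the same variable of $\bar z_j$ for all $e\in I$.
Consider the probe with the head of $s$ that has this variable at each
$j\in J$ and has $u_j$ elsewhere.

Given $e\in I$, descend from $F$ along reached positions for as long as the
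head is a $k_j$ with $j\in J$. The descent cannot stop at a rigid position,
since $w_e(s)=0$. So it stops at a head $k_j$ with $j\notin J$, and the probe
has value $u_j$. As $I$ is inseparable, $j$ does not depend on $e$. The child
$s_j$ is used throughout $I$, so $w_I(s_j)=0$. By the induction hypothesis it
has a single value $z$ on $I$. Since $j\notin J$, the variable $z$ is not among
$\bar z_j$. Hence $s^e=z$ for all $e\in I$.
\end{proof}

Call a node $s$ \emph{proper} for $I$ if it is a jump, a rigid node, or a call
with $w_{I_j}(s_j)<w_I(s)$ for every $j$.

\begin{lemma}\label{lem:proper}
If $I$ is inseparable, then for each node $s$ there is a node $s'\equiv_I s$
that is proper for $I$. Its constants and free variables are among those of $s$.
\end{lemma}

\begin{proof}
We use induction on $s$. If $w_I(s)=0$, Lemma~\ref{lem:zero} provides a jump.
Otherwise we may assume that $s$ is a call with $w_{I_j}(s_j)=w_I(s)>0$ for
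some $j$. Let $s\langle y\rangle$ denote $s$ with its $j$th argument replaced
by $\lambda\bar z_j.y$. Let $\sigma$ replace each $z_{j,l}$ by
$s\langle z_{j,l}\rangle$, and let $u$ be a fresh jump variable. We first
compare these terms at each $e\in I$.

\case{$w_e(s)>0$}
By Lemma~\ref{lem:used}(1), the equality of the two sums holds term by term. So
$w_e(s_j)=w_e(s)$, no rigid position is reached, exactly one position
$k_j\,Q_1\ldots Q_q$ is reached, and all other used children have weight zero.
Each position above $k_j\,\bar Q$ therefore just passes on the value of one of
its arguments. It follows that $s\langle u\rangle^e=u$ and that
$s^e=s_j^e[\val(Q_l)/z_{j,l}]_l$. If $z_{j,l}$ occurs in $s_j^e$, then
$\val(Q_l)$ does not depend on the $j$th child, by Lemma~\ref{lem:used}(3).
Hence it equals $s\langle z_{j,l}\rangle^e$. It is a jump variable because
$w_e(s_j)=w_e(s)$.

\case{$w_e(s)=0$}
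The reached positions form a path on which no position is rigid. If $s_j$ is
not used, then $s\langle u\rangle^e=s^e$, which is a jump variable other than
$u$. If $s_j$ is used, then $s\langle u\rangle^e=u$ and $s_j^e$ is a jump
variable. When this variable is $z_{j,l}$ we have
$s^e=s\langle z_{j,l}\rangle^e$, and otherwise $s^e=s_j^e$.

\smallskip
Thus $w_I(s\langle u\rangle)=0$. The first case occurs for some $e$, so
Lemma~\ref{lem:zero} gives $s\langle u\rangle^e=u$ throughout $I$. Hence $s_j$
is used throughout $I$. The two cases now show that $s\equiv_I s_j\sigma$. They
also show that $(z\sigma)^e$ is a jump variable whenever $e\in I$ and the jump
variable $z$ occurs in $s_j^e$.

The induction hypothesis gives a proper $s''\equiv_I s_j$, and then
$s\equiv_I s''\sigma$. The node $s''$ has positive weight, so it is not a jump.
If it is rigid, so is $s''\sigma$. If it is a call, then by
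Lemma~\ref{lem:used}(2) the only effect of $\sigma$ on the values of its used
arguments is to replace free jump variables by free jump variables. This
changes neither reached positions nor the weights of used children. So
$s''\sigma$ is proper.
\end{proof}

Fix a constant $d$ of type $o$.

\begin{theorem}[Small Solutions]\label{th:small}
Let $t$ be a canonical solution of a nonempty interpolation system of order at
most four, and let $\Delta=\sum_e|N_e|$. Let $a\ge1$ bound the number of
arguments of each $x_i$ and of each head in $t$. Then there is a solution $t'$
with $|t'|\le4a^2\Delta^3$ whose constants other than $d$ occur in $t$.
\end{theorem}

\begin{proof}
We define by recursion a node $C(s,I)\equiv_I s$, with $C(s,\emptyset)=d$.
\begin{itemize}
\item If $I$ is separable, take a probe that witnesses this. Replace each $u_j$
in it by $C(s,I^j)$, where $I^j$ is the set of $e\in I$ at which the probe has
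value $u_j$.
\item If $I$ is inseparable, take the proper node $s'$ of
Lemma~\ref{lem:proper} and replace each of its children $s'_j$ by
$C(s'_j,I_j)$. Values on $I$ are preserved, for calls by
Lemma~\ref{lem:used}(3).
\end{itemize}
Refer to $w_I(s)$ as the weight of the invocation $C(s,I)$. In both clauses
the weights of the recursive invocations add up to at most $w_I(s)$, and the
quantity $|I|+w_I(s)$ decreases in each of them.

For $t=\lambda\bar x.s_0$, let $t'=\lambda\bar x.\,C(s_0,E)$. This term is
closed and is a solution. Since $|E|\le w_E(s_0)=\Delta$, the invocations of
positive weight form a tree with at most $\Delta$ leaves and at most $2\Delta$
levels. So there are at most $2\Delta^2$ of them. An invocation of weight zero
only splits its set by probes until it ends in jumps. It uses fewer than
$\Delta$ probes and yields at most $a\Delta$ heads. Hence
$|t'|\le2\Delta^2(1+a\cdot a\Delta)\le4a^2\Delta^3$.
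\end{proof}

The bound does not involve the sizes of the $M_{e,i}$. We rely on this below.

\subsection{From Interpolation to Matching}

Fix a problem $M=N$ of type $o$ whose unknowns $X_i$ have order at most four.
A constant that is foreign to the problem can be replaced in any solution by
$\lambda\bar y.d$. So we consider only the constants of the problem, $d$, and
one more constant $\Omega:o$ that we reserve for the analysis. Let
$\mathcal A$ be the set of subexpressions of the types in the problem. The
bound variables of a canonical solution then have types in $\mathcal A$.

\begin{definition}[Data and Truncation]
A \emph{datum} is a canonical term of a type in $\mathcal A$ of order at most
two that is built from these constants and from variables with types in
$\mathcal A$, other than the unknowns. A datum $K$ is \emph{small} if
$|K|\le|N|$ and $\Omega$ does not occur in $K$. Its \emph{truncation} $\cut K$
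is $K$ if $K$ is small and $\lambda\bar z.\Omega$ otherwise. We write
$K\sqsubseteq K'$ if $K=K'$ or $K$ is not small.
\end{definition}

The relation $\sqsubseteq$ is transitive, and
$K\sqsubseteq\cut K\sqsubseteq K$.

\begin{lemma}\label{lem:mono}
Let $Q$ be a term of type $o$ over the same symbols, and let
$K_j\sqsubseteq K'_j$ for each $j$. Then
$\nf(Q[\bar K/\bar k])\sqsubseteq\nf(Q[\bar K'/\bar k])$.
\end{lemma}

\begin{proof}
We may assume that no $k_j$ is free in the data. Substitute the small $K_j$,
which equal the corresponding $K'_j$, and let $Q'$ be the resulting canonical
form. If none of the other $k_j$ occurs in $Q'$, both sides equal $Q'$.
Otherwise take an outermost occurrence of one of them. In
$\nf(Q[\bar K/\bar k])$ it becomes the body of $K_j$ with terms substituted for
variables of type $o$. Since $K_j$ is not small, neither is this canonical form.
\end{proof}

Call a bound variable of $M$ \emph{flexible} if it is bound by the leading
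abstractions of an argument of an unknown. Such a variable has order at most
two. An \emph{environment} for a subterm $Q$ of $M$ of type $o$ assigns data to
the flexible variables in whose scope $Q$ lies. For an environment $\rho$ and a
substitution $\theta$ for the unknowns, we put
$[Q]^\rho_\theta=\nf(Q\theta\rho)$. Up to the renaming of variables that do not
occur in $M$, a truncated environment has a description of polynomial length.
So there are at most exponentially many.

\begin{lemma}\label{lem:exp}
If $M=N$ is solvable, then it has a solution of size at most exponential in a
polynomial of the size of the problem.
\end{lemma}

\begin{proof}
Let $\theta$ be a solution. We form an interpolation system for each $X_i$. For
each subterm $Q=X_i\,P_1\ldots P_m$ of $M$ and each truncated $\rho$, up to
renaming, such that $[Q]^\rho_\theta$ is small, it contains the equation
\[
X_i\;\nf(P_1\theta\rho)\ldots\nf(P_m\theta\rho)=[Q]^\rho_\theta .
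\]
The term $X_i\theta$ solves this system, whose right-hand sides have
exponential total size. Theorem~\ref{th:small} gives a solution $t'_i$ of
exponential size. If the system is empty we take $t'_i=\lambda\bar x.d$. Let
$\theta'$ map each $X_i$ to $t'_i$.

We show by induction on $Q$ that
$[Q]^\rho_\theta\sqsubseteq[Q]^\rho_{\theta'}$ for every $\rho$. By
Lemma~\ref{lem:mono}, it is enough to treat truncated $\rho$.

\case{the head is a constant or a bound variable that is not flexible}
The head survives on both sides. If $[Q]^\rho_\theta$ is small, so are the
bodies of its arguments, and the induction hypothesis applies to them.

\case{$Q=k\,Q_1\ldots Q_q$ with $k$ flexible}
Use the induction hypothesis for the $Q_l$, and then Lemma~\ref{lem:mono} for
the term $\rho(k)\,y_1\ldots y_q$ with fresh $\bar y$.

\case{$Q=X_i\,P_1\ldots P_m$}
Put $A_j=P_j\theta\rho$ and $A'_j=P_j\theta'\rho$. The induction hypothesis for
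the body of $P_j$ gives $\nf(A_j\bar K)\sqsubseteq\nf(A'_j\bar K)$ for all data
$\bar K$. An inner induction gives
$\nf(s[\bar A/\bar x])\sqsubseteq\nf(s[\bar A'/\bar x])$ for each node $s$ of
$t'_i$. Indeed, jumps and rigid nodes are immediate. At a call whose arguments
yield the data $\bar K\sqsubseteq\bar K'$, Lemma~\ref{lem:mono} gives
\[
\nf(A_j\bar K)\sqsubseteq\nf(A_j\bar K')\sqsubseteq\nf(A'_j\bar K').
\]
If $[Q]^\rho_\theta$ is small, the choice of $t'_i$ now gives
$[Q]^\rho_\theta=\nf(t'_i\bar A)\sqsubseteq\nf(t'_i\bar A')=[Q]^\rho_{\theta'}$.

\smallskip
Taking $Q=M$, and noting that $N$ is small, we get $\nf(M\theta')=N$.
\end{proof}

\begin{theorem}\label{th:four}
Matching of order at most four is NEXPTIME-complete.
\end{theorem}

\begin{proof}
Guess a canonical substitution $\theta$ within the bound of
Lemma~\ref{lem:exp}. To check it, tabulate $\cut{[Q]^\rho_\theta}$ for all
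subterms $Q$ of $M$ of type $o$ and all truncated $\rho$, treating smaller
subterms first. By Lemma~\ref{lem:mono}, truncating intermediate data does not
change a truncated result. When the head of $Q$ is not an unknown, an entry is
obtained in polynomial time from those for the arguments. When
$Q=X_i\,\bar P$, traverse $X_i\theta$ from the leaves upwards and compute the
truncated value of each node. At a call with head $x_j$, this value is the
entry for the body of $P_j$ under $\rho$ extended by the truncated values of
the arguments. There are exponentially many entries and each takes exponential
time. Accept if the entry for $M$ is $N$.

Hardness is due to Wierzbicki~\cite{Wie99}. We include an argument for our
input convention. It is NEXPTIME-hard to decide whether there are Boolean
functions $Y_1,\ldots,Y_m$ that satisfy $\forall b_1\ldots b_l.\,\varphi$,
where $\varphi$ is built by \emph{nand} from the $b_j$ and from applications of
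the $Y_i$ to some of them~\cite{PR79}. Represent truth values by
$\mathbf t=\lambda uv.u$ and $\mathbf f=\lambda uv.v$, regard the $Y_i$,
$\mathit{All}$ and $\mathit{Nand}$ as unknowns, and take the equations
\begin{gather*}
\mathit{All}=\lambda kuv.\,k\,\mathbf t\,(k\,\mathbf f\,u\,v)\,v,\qquad
\mathit{Nand}=\lambda pquv.\,p\,(q\,v\,u)\,u,\\
\mathit{All}\,(\lambda b_1.\ldots\mathit{All}\,(\lambda b_l.\,\varphi)\ldots)
=\mathbf t .
\end{gather*}
They have order four and canonical forms of polynomial size. Satisfying
functions yield a solution, as all Boolean functions are definable.
Conversely, in a solution, an application of $Y_i$ to truth values is either a
truth value or has a constant head. In the second case it never comes to the
head during the reduction to $\mathbf t$, so it may be read as either truth
value.
\end{proof}

\section{Testing Terms of Order Five}\label{sec:tests}

This section describes a family of fifth-order equations, which we call tests.
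The first subsection defines them. The second computes the outcome of a test on
an arbitrary term by an operation on words. The third puts this computation in
the form needed for Section~\ref{sec:tilings}.

\subsection{Candidates and Tests}

Fix a finite set $T$, whose members will later be tiles. There are seven
\emph{channels}: the \emph{roll} channels $\ch r,\ch s$, the \emph{chain}
channels $\ch p,\ch q,\ch t$, and the \emph{vertical} channels $\ch v,\ch w$.
From now on $\bar z$ and $\bar k$ are tuples indexed by the channels. Writing
$\alpha^n\to\alpha'$ for $n$ successive arguments of type $\alpha$, we put
\[
\mathbf B=o\to o\to o,\qquad
\mathbf Y=\mathbf B^7\to o,\qquad
\mathbf D=\mathbf Y\to\mathbf B^7\to o.
\]
These types have orders two, three and four. Our unknown $X$ has the
fifth-order type $\mathbf D^{|T|}\to\mathbf Y\to o$. The parameters are
$c,\bot:o$ and $f:o\to o$.

\begin{definition}[Candidates]
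A \emph{candidate} is a canonical term $\lambda(x_a)_{a\in T}\,y.\,N$ of the
type of $X$ that has no constants and no free variable except possibly $\bot$.
\end{definition}

Inside a candidate, the context grows by blocks of two forms: seven variables
$\bar z$ of type $\mathbf B$, or two variables $u_1,u_2$ of type $o$. Listing
the possible heads gives the grammar
\[
N::=\bot\mid u\mid z_\gamma\,N\,N\mid y\,\bar k\mid
x_a\,(\lambda\bar z.N)\,\bar k,
\qquad\qquad k::=\lambda u_1u_2.\,N .
\]
We call $z_\gamma$ a \emph{port} on the channel $\gamma$, and $k$ a
\emph{script}. Informally, $x_a$ creates a component with ports $\bar z$. When
one of these ports is used, the component reacts by running some of its
scripts $\bar k$.

\begin{definition}[Tests]
A \emph{test} consists of the following.
\begin{enumerate}
\item A \emph{bit} $b\in\{1,2\}$. We put $b_\gamma=b$ for chain channels
$\gamma$, and $b_\gamma=1$ for the others.
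\item A \emph{schedule} $S$, which is a word over the channels and $f$.
\item For each $a\in T$ and each channel $\gamma$, a \emph{reaction}
$R(a,\gamma)$, which is a word over the channels, $f$ and $\bot$. We write
$R(\gamma)=\omega$ when $R(a,\gamma)=\omega$ for all $a$.
\item Optionally, a \emph{guard} $\mu\prec\nu$ on a set $G\subseteq T$, where
$\mu$ and $\nu$ are distinct channels. A guard is allowed only if $f$ occurs
neither in the schedule nor in a reaction. Without a guard we take
$G=\emptyset$.
\item A \emph{target}, which is $c$ or $f\,c$.
\end{enumerate}
\end{definition}

For a word $\omega$ of this kind we define a term $\omega[\bar k;N]$ by
\begin{gather*}
\eps[\bar k;N]=N,\qquad
(f\omega)[\bar k;N]=f\,(\omega[\bar k;N]),\qquad
(\bot\omega)[\bar k;N]=\bot,\\
(\gamma\omega)[\bar k;N]=
\begin{cases}
k_\gamma\,(\omega[\bar k;N])\,\bot&\text{if }b_\gamma=1,\\
k_\gamma\,\bot\,(\omega[\bar k;N])&\text{if }b_\gamma=2.
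\end{cases}
\end{gather*}

\begin{definition}[The Equation of a Test]
Given $a\in T$, let $O_\gamma=\lambda u_1u_2.\,R(a,\gamma)[\bar k;u_{b_\gamma}]$.
If $a\in G$, let $\bar O'$ agree with $\bar O$ except that
\[
O'_\nu=\lambda u_1u_2.\,\bot,\qquad O'_\mu=\lambda u_1u_2.\,m\,\bar O .
\]
Let $A_a$ be $\lambda m\,\bar k.\,m\,\bar O'$ if $a\in G$, and
$\lambda m\,\bar k.\,m\,\bar O$ otherwise. The equation of the test is
\[
X\;(A_a)_{a\in T}\;(\lambda\bar k.\,S[\bar k;c])=\text{its target}.
\]
A candidate \emph{passes} the test if it satisfies this equation.
\end{definition}

A guarded component fails if its port on $\nu$ is used before its port on
$\mu$. Once the port on $\mu$ is used, it starts $m$ again without this
restriction.

\subsection{Traces}

Fix a test. Traces are words over $c$, $\bot$, $f$, the ports and the variables
$u$.

\begin{definition}[Traces]
The \emph{trace} $\tr(N)$ is defined by recursion on $N$, together with two
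auxiliary notions. For a script $k=\lambda u_1u_2.N$, the word
$\word_\gamma(k)$ is the longest prefix of $\tr(N)$ without $u_1$ and $u_2$,
with $\bot$ appended if the next letter is $u_{3-b_\gamma}$. The word
$\omega\{\bar k\}$ results from $\omega$ by replacing each channel $\gamma$
with $\word_\gamma(k_\gamma)$. We put
\[
\tr(\bot)=\bot,\quad\tr(u)=u,\quad
\tr(z_\gamma N_1N_2)=z_\gamma\,\tr(N_{b_\gamma}),\quad
\tr(y\,\bar k)=S\{\bar k\}\,c .
\]
The trace of $x_a\,(\lambda\bar z.N)\,\bar k$ is obtained from $\tr(N)$ in two
steps. First, if $a\in G$, insert $\bot$ before each $z_\nu$ that has no
$z_\mu$ to its left. Then replace each $z_\gamma$ with $R(a,\gamma)\{\bar k\}$.
\end{definition}

\begin{theorem}\label{th:trace}
A candidate passes a test if and only if the trace of its body, read up to and
including the first $c$ or $\bot$, spells the target.
\end{theorem}

\begin{proof}
Interpret $o$ as the set $U$ of all terms $f^n c$ and $f^n\bot$, and function
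types as full function spaces. Give $c$, $\bot$ and $f$ their evident meanings,
and give $x_a$ and $y$ the meanings of the corresponding arguments in the
equation. For a candidate, the canonical form of the left side belongs to $U$.
It is therefore equal to the denotation of the candidate's body.

Call an assignment $\rho$ \emph{admissible} if it maps each port $z_\gamma$ to
a function $(v_1,v_2)\mapsto g(v_{b_\gamma})$ for some $g:U\to U$. If the test
has a guard, we require $g$ to be the identity or a constant function. Under
$\rho$ each letter denotes a function on $U$: a port denotes its $g$, the
letter $f$ denotes $f$, and $c$, $\bot$ and $u$ denote constant functions. A
word denotes the composite of its letters, the leftmost being outermost. We
prove by induction on $N$ that, for admissible $\rho$,
\begin{equation}\label{eq:trace}
\text{$\tr(N)$ denotes the constant function with value $\sem N\rho$.}
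\end{equation}
This implies the theorem.

Suppose that \eqref{eq:trace} holds for the body of a script $k$. Then
$\sem k\rho$, applied to $v$ in position $b_\gamma$ and to $\bot$ in the other
position, gives $\sem{\word_\gamma(k)}\rho\,(v)$. So if \eqref{eq:trace} holds
for the bodies of $\bar k$, we have
\begin{equation}\label{eq:word}
\sem{\omega[\bar k;N']}\rho=\sem{\omega\{\bar k\}}\rho\,(\sem{N'}\rho).
\end{equation}
The cases of \eqref{eq:trace} for $\bot$, $u$ and ports are immediate, and the
case for $y$ follows from \eqref{eq:word}. It remains to consider
$x_a\,(\lambda\bar z.N)\,\bar k$.

For a word $\omega$, let $\omega^*$ be the result of replacing each $z_\gamma$
with $R(a,\gamma)\{\bar k\}$. By \eqref{eq:word}, assigning $\bar O$ to
$\bar z$ makes each letter $z_\gamma$ denote the same function as $z_\gamma^*$.
This assignment is admissible. Indeed, under a guard no trace contains $f$, so
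every word involved denotes the identity or a constant function. By the
induction hypothesis, $\tr(N)^*$ denotes the constant function whose value is
$V=\sem{(\lambda\bar z.N)\,\bar O}\rho$. This settles the case $a\notin G$.

If $a\in G$, then $\bar O'$ is assigned to $\bar z$. This is also admissible:
now $z_\nu$ denotes the constant $\bot$ and $z_\mu$ the constant $V$. We apply
the induction hypothesis to this assignment. If neither port occurs in
$\tr(N)$, the value is $V$, as required. Otherwise let $\omega$ be the part of
$\tr(N)$ before the first such port, and let $g$ be the function denoted by
$\omega^*$.

\case{the first such port is $z_\nu$}
The value is $g(\bot)$, and the trace begins with $\omega^*\bot$.

\case{the first such port is $z_\mu$}
The value is $g(V)$. No $\bot$ is inserted, so the trace is $\tr(N)^*$, which
denotes the constant $V$. This word begins with $\omega^*$, so $V$ lies in the
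image of $g$. As $g$ is the identity or constant, $g(V)=V$.
\end{proof}

\subsection{Networks, Runs and Paths}

\begin{definition}[Networks and Runs]
A candidate is a \emph{network} if its body is $N_n$ for some $n\ge0$, where
\[
N_0=y\,\bar k^0,\qquad N_j=x_{a_j}\,(\lambda\bar z^j.\,N_{j-1})\,\bar k^j .
\]
We call $1,\ldots,n$ its \emph{cells} and $0$ its \emph{root}. The \emph{run}
of a test on a network is formed by starting from $S\{\bar k^0\}\,c$ and, for
$j=1,\ldots,n$ in turn, inserting $R(a_j,\gamma)\{\bar k^j\}$ after each
occurrence of each port $z^j_\gamma$. A \emph{violation} is an occurrence of
$z^j_\nu$ in the run, with $a_j\in G$, that has no $z^j_\mu$ to its left.
\end{definition}

The ports free in $\bar k^j$ belong to cells greater than $j$. So all
occurrences of the ports of cell $j$ are present before step $j$. Hence the
trace of the body is the run with $\bot$ inserted before each violation and
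with all ports then deleted.

Call a test \emph{marked} if its schedule begins with $f$ and its target is
$f\,c$. Such a test permits only one use of $y$.

\begin{lemma}\label{lem:run}
Consider the run of a test on a network.
\begin{enumerate}
\item If the test is marked and is passed, then the run contains no $\bot$, and
no $f$ other than its first letter.
\item Suppose that $c$ occurs in the run only at its end. Then the test is
passed if and only if the run has no $\bot$, no violation, and as many
occurrences of $f$ as the target.
\end{enumerate}
\end{lemma}

\begin{proof}
The second claim is immediate from Theorem~\ref{th:trace}. For the first, an
induction on terms shows that in a marked test each $c$ in a trace has an $f$
to its left. The same then holds in each word $\word_\gamma(k)$. Write the run
as $f\,\omega\,c$. If $\omega$ contains any of $c$, $f$ and $\bot$, then the
first such letter is not $c$, and so the target is missed.
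\end{proof}

\begin{definition}[Paths]
The \emph{path} $\pi_b(N)$ for the bit $b$ is given by
\begin{gather*}
\pi_b(\bot)=\bot,\qquad\pi_b(u)=u,\qquad\pi_b(y\,\bar k)=y,\\
\pi_b(z_\gamma N_1N_2)=z_\gamma\,\pi_b(N_{b_\gamma}),\qquad
\pi_b(x_a\,(\lambda\bar z.N)\,\bar k)=\pi_b(N).
\end{gather*}
The path of a script $k=\lambda u_1u_2.N$ is that of $N$. A port on this path
is \emph{local} if it is bound within $k$. We call $k$ a \emph{$\gamma$-script
for $b$} if its path consists of ports on $\gamma$ followed by $u_{b_\gamma}$.
\end{definition}

\begin{lemma}\label{lem:path}
Let $k$ be one of the scripts $k^j_\gamma$ of a network, and consider a test
with bit $b$. Let $P$ be the longest prefix of the path of $k$ that consists of
ports on $\gamma$, and let $\ell$ be the next letter.
\begin{enumerate}
\item If $\ell=u_{b_\gamma}$ and $P$ has no local port, then
$\word_\gamma(k)=P$.
\item If $\ell=u_{b_\gamma}$ and $R(\gamma)=\eps$, then $\word_\gamma(k)$
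results from $P$ by deleting each local port or replacing it with $\bot$. Under
a guard $\mu\prec\gamma$ on $T$, each local port is replaced with $\bot$.
\item Suppose that the test is marked, that $R(\gamma)=\eps$ and that
$\ell\ne u_{b_\gamma}$. If $\ell$ is a port on $\delta$, suppose also that
$R(\delta)=\bot$. Then $\word_\gamma(k)$ contains $\bot$, $f$, or a port whose
reaction is $\bot$.
\end{enumerate}
\end{lemma}

\begin{proof}
The recursion for the trace follows the path, and each $x_a$ on the way
rewrites only its own ports. This gives the first two claims. In the third, the
trace of the body begins with the ports of $P$ that are not local. The next
letter is $f$ if $\ell=y$, and it is $\bot$ if $\ell$ is $\bot$ or a local
port. Otherwise it is $\ell$ itself, which is then a free port or
$u_{3-b_\gamma}$. In the last case $\word_\gamma(k)$ ends in $\bot$.
\end{proof}

\section{Encoding Tilings in Fifth-Order Matching}\label{sec:tilings}

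We recall an undecidable tiling problem and associate tests with each of its
instances. We then show that the tests can all be passed exactly when there is
a tiling.

\subsection{Tilings of Rectangles}

A \emph{tile} is a quadruple of colours for its west, south, east and north
edges. One colour, written $0$, is called white. A \emph{tiling} by a finite
set $T$ fills a nonempty rectangle with copies of its tiles so that adjacent
edges agree and exactly the boundary edges are white. The following fact is
standard, and we include the construction for completeness.

\begin{lemma}\label{lem:tiling}
The halting problem reduces to the existence of a tiling.
\end{lemma}

\begin{proof}
Take a deterministic Turing machine with a one-way tape, blank $\square$,
initial state $q_0$ and halting state $h$. Let $\sigma,\tau$ range over tape
symbols, $i,i'$ over $\{0,1\}$, $l$ over $\{0,3\}$ and $r$ over $\{0,4\}$. Use
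the following tiles, where a move takes $(q,\sigma)$ to $(q',\sigma')$.
\[
\begin{array}{ll}
\text{first row}&(0,0,2,(q_0,\square)),\ (2,0,2,\square),\ (2,0,0,\square)\\
\text{copying}&(i,\sigma,i',\sigma)\\
\text{a move right}&(i,(q,\sigma),q'_{\to},\sigma'),\
  (q'_{\to},\tau,i,(q',\tau))\\
\text{a move left}&(q'_{\gets},(q,\sigma),i,\sigma'),\
  (i,\tau,q'_{\gets},(q',\tau))\\
\text{last row}&(l,\sigma,3,0),\ (l,(h,\sigma),r,0),\ (4,\sigma,r,0)
\end{array}
\]
The north edges of the bottom row spell the initial configuration on a finite
piece of blank tape. Each intermediate row performs one step. The top row can
be placed exactly on a halting configuration. So there is a tiling if and only
if the machine reaches $h$.
\end{proof}

Call a tile \emph{left}, \emph{bottom}, \emph{right} or \emph{top} if its west,
south, east or north edge, respectively, is white. Call it \emph{final} if it
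is both top and right. We use two relations on tiles.
\begin{itemize}
\item $H(a,a')$ holds if the east edge of $a$ equals the west edge of $a'$ and,
unless $a$ is right, the two tiles agree on being bottom and on being top.
\item $V(a,a')$ holds if the north edge of $a$ equals the south edge of $a'$
and is not white, and the two tiles agree on being left and on being right.
\end{itemize}

\subsection{The Tests for a Set of Tiles}

\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\small
\begin{tabular}{|l|l|l|p{5.1cm}|l|}
\hline
 & one test for each & $S$ & reactions & guard\\
\hline
T0 & & $f$ & all $\bot$ & \\
T1 & $\gamma$, $b$ & $f\gamma$ & $R(\gamma)=\eps$, others $\bot$ & \\
T2 & $\{\mu,\nu\}=\{\ch r,\ch s\}$ & $\mu\nu$ & & $\mu\prec\nu$ on $T$\\
T3 & roll $\kappa$, non-roll $\gamma$, $b$ & $f\kappa$ &
 $R(\kappa)=\gamma$, $R(\gamma)=\eps$, others $\bot$ & \\
T4 & non-roll $\gamma$ & $\ch{rs}\gamma$ & $R(\ch s)=\gamma$ &
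 $\ch r\prec\gamma$ on $T$\\
\hline
T5 & chain $\gamma$ & $\gamma$ &
 $R(a,\gamma)=f$ if $a$ is final, and $\gamma$ otherwise & \\
T6 & chain $\gamma$ & $\gamma\ch r$ & $R(\gamma)=\gamma$ &
 $\gamma\prec\ch r$ on $T$\\
\hline
T7 & & $\ch q$ & $R(a,\ch q)=\bot$ unless $a$ is left & \\
T8 & $a\in T$ & $\ch p$ & $R(a,\ch p)=\ch{qp}$,\newline
 $R(a',\ch p)=\ch p$ for $a'\ne a$,\newline
 $R(a',\ch q)=\bot$ unless $H(a,a')$ & \\
T9 & $a\in T$, vertical $\gamma$ & $\ch p$ & $R(a,\ch p)=\gamma\ch p$,\newline
 $R(a',\ch p)=\ch p$ for $a'\ne a$,\newline
 $R(a',\gamma)=\bot$ unless $V(a,a')$ & \\
T10 & & $\ch p$ & $R(\ch p)=\ch{vp}$ & $\ch v\prec\ch p$ on non-bottom tiles\\
T11 & $\{\gamma,\delta\}=\{\ch v,\ch w\}$ & $\ch p$ &
 $R(\ch p)=\delta\gamma\ch p$, $R(\gamma)=\ch q$ &
 $\ch q\prec\delta$ on non-left tiles\\
T12 & $\{\gamma,\delta\}=\{\ch v,\ch w\}$ & $\ch p$ &
 $R(\ch p)=\ch t\gamma\ch p$, $R(\ch t)=\delta$,\newline $R(\gamma)=\ch q$ &
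 $\delta\prec\ch q$ on non-left tiles\\
\hline
\end{tabular}
\caption{The Tests for a Set $T$ of Tiles}
\label{fig:tests}
\end{figure}

Figure~\ref{fig:tests} lists the tests, under the following conventions. The
target is $f\,c$ in T0, T1, T3 and T5, and it is $c$ elsewhere. Unless stated
otherwise, the bit is $1$ and reactions are empty. In T2, T11 and T12 both
orderings of the two channels are included. Finally, \emph{all chain channels
are deleted from the reaction words of a final tile}.

\begin{lemma}\label{lem:complete}
If there is a tiling by $T$, then some closed candidate passes all the tests.
\end{lemma}

\begin{proof}
Let the tiling have width $W$. List its tiles as $a_1,\ldots,a_n$, row by row
from the bottom and from left to right. Only $a_n$ is final. Form the network
with these tiles and the scripts
\begin{align*}
k^0_\kappa&=\lambda u_1u_2.\,z^1_\kappa\,(z^2_\kappa\,(\cdots
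 (z^n_\kappa\,u_1\,u_1)\cdots)\,u_1)\,u_1&&\text{for roll }\kappa,\\
k^i_\gamma&=\lambda u_1u_2.\,z^{i+1}_\gamma\,u_1\,u_2
 &&\text{for chain }\gamma\text{ and }0\le i<n,\\
k^i_\gamma&=\lambda u_1u_2.\,z^{i+W}_\gamma\,u_1\,u_2
 &&\text{for vertical }\gamma\text{ and }1\le i\le n-W.
\end{align*}
Let all other scripts be $\lambda u_1u_2.u_1$. Lemma~\ref{lem:path}(1) applies
to every script that enters a run, so we may use Lemma~\ref{lem:run}(2).

In T0, T1 and T3, no port with reaction $\bot$ occurs. In T2, T4 and T6, the
first channel of the schedule visits every cell, so there is no violation. The
run of T5 is $z^1_\gamma\cdots z^n_\gamma\,f\,c$. The tests T7--T9 are passed
because $a_1$ is left and $H(a_i,a_{i+1})$ and $V(a_i,a_{i+W})$ hold.

In T10--T12, let \emph{stage} $i$ be the part of the run from $z^i_{\ch p}$ up
to the next port on $\ch p$ or the end. In T10, if $a_j$ is not bottom then
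$z^j_{\ch v}$ occurs in stage $j-W$, before $z^j_{\ch p}$. For T11 and T12, let
$a_{j+1}$ not be left. If it is bottom, neither $z^{j+1}_{\ch q}$ nor
$z^{j+1}_\delta$ occurs. Otherwise $z^{j+1}_{\ch q}$ occurs in stage $j-W$. The
port $z^{j+1}_\delta$ occurs in the following stage in T11, and earlier in the
same stage in T12.
\end{proof}

\subsection{Extracting a Tiling from a Solution}

Throughout this subsection we fix a candidate that passes all the tests.

\begin{lemma}\label{lem:root}
The candidate is a network, and each $k^0_\gamma$ is a $\gamma$-script for both
bits. The paths of $k^0_{\ch r}$ and $k^0_{\ch s}$ have no local ports, and
they mention the same cells.
\end{lemma}

\begin{proof}
Descend from the body through the first arguments of heads $x_a$ until another
head is met. No variable $u$ is in scope there. If that head were $\bot$ or a
port, the trace for T0 would begin with $\bot$. So it is $y$, and we have a
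network.

If $k^0_\gamma$ were not a $\gamma$-script for $b$, then by
Lemma~\ref{lem:path}(3) the run of T1 would contain $\bot$ or a second $f$.
This contradicts Lemma~\ref{lem:run}(1).

The run of T2 is $\word_\mu(k^0_\mu)\,\word_\nu(k^0_\nu)\,c$. By
Lemma~\ref{lem:path}(2) it has no other $c$, so by Lemma~\ref{lem:run}(2) it
has no $\bot$ and no violation. Hence the path of $k^0_\nu$ has no local port,
and each cell on it is also on the path of $k^0_\mu$. Now use both orderings.
\end{proof}

Call the cells on these two paths \emph{active}. Call a script $k^j_\gamma$
\emph{relevant} in the following cases: $j=0$; or $j$ is active and $\gamma$ is
vertical; or $j$ is active, $\gamma$ is a chain channel and $a_j$ is not final.
The \emph{list} of a script is the sequence of ports on its path for the
bit~$1$.

\begin{lemma}\label{lem:lists}
Each relevant script $k^j_\gamma$ is a $\gamma$-script for both bits, and its
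list consists of ports of active cells. If $\gamma$ is a chain channel, this
list is nonempty.
\end{lemma}

\begin{proof}
For $j=0$ the first claim is part of Lemma~\ref{lem:root}. Let $j$ be active,
fix $b$, and let $\ell$ be the first letter on the path of $k^j_\gamma$ that is
not a port on $\gamma$. Choose a roll channel $\kappa$ such that $\ell$ is not
a port on $\kappa$. The run of T3 for $\kappa$, $\gamma$ and $b$ contains
$z^j_\kappa$, and therefore contains the letters of
$\word_\gamma(k^j_\gamma)$. Lemmas~\ref{lem:path}(3) and~\ref{lem:run}(1) then
force $\ell=u_{b_\gamma}$.

For roll channels the second claim is also part of Lemma~\ref{lem:root}. For
any other $\gamma$, consider T4. Its run is made of the two roll lists, the
words of all relevant scripts on $\gamma$, and a final $c$. By
Lemma~\ref{lem:path}(2) there is no other $c$. So the run has no $\bot$, which
excludes local ports, and no violation, which excludes cells that are not
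active.

Finally, let $\gamma$ be a chain channel. A path without ports is the same for
both bits. But the path of $k^j_\gamma$ ends in $u_1$ for one bit and in $u_2$
for the other. So the list is nonempty.
\end{proof}

The tests T5--T12 have bit $1$, and their runs involve only relevant scripts.
By Lemma~\ref{lem:path}(1), the word of each such script is its list. Thus
Lemma~\ref{lem:run}(2) applies to all these runs.

Renumber the active cells as $1,\ldots,n$, keeping their order.

\begin{lemma}\label{lem:chain}
We have $n\ge1$, and $a_i$ is final only for $i=n$. For each chain channel
$\gamma$ and $0\le i<n$, the list of $k^i_\gamma$ is just $z^{i+1}_\gamma$.
Moreover, $a_n$ is final.
\end{lemma}

\begin{proof}
In the run of T5, each occurrence of a port $z^j_\gamma$ gives rise to at least
one $f$. This follows by downward induction on $j$: either $a_j$ is final, or
its list is nonempty and mentions only greater cells. The run contains exactly
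one $f$. So the list of $k^0_\gamma$ has a single entry, in a cell $j_1$. If
$a_{j_1}$ is not final, its list has a single entry, in a cell $j_2$, and so
on. We obtain cells $j_1<\cdots<j_l$, of which exactly the last has a final
tile.

The run of T6 is $z^{j_1}_\gamma\cdots z^{j_l}_\gamma$ followed by the list of
$k^0_{\ch r}$ and by $c$. As there is no violation, every active cell is among
the $j_i$. Hence $l=n$ and $j_i=i$.
\end{proof}

For a vertical channel $\gamma$, call an active cell $i$ a
\emph{$\gamma$-source} of $j$ if $z^j_\gamma$ is in the list of $k^i_\gamma$.
In that case $i<j$. We write $\src_\gamma(j)$ for the least such $i$, when
there is one. A cell may have many sources, but the least ones are forced to
line up.

\begin{lemma}\label{lem:grid}
The following hold.
\begin{enumerate}
\item The tile $a_1$ is left, and $H(a_i,a_{i+1})$ holds for $1\le i<n$. If $i$
is a source of $j$ on either vertical channel, then $V(a_i,a_j)$ holds.
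\item If $a_j$ is not bottom, then $j$ has a $\ch v$-source.
\item Let $\{\gamma,\delta\}=\{\ch v,\ch w\}$. If $j<n$ has a $\gamma$-source
and $a_{j+1}$ is not left, then $j+1$ has a $\delta$-source and
$\src_\delta(j+1)=\src_\gamma(j)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:chain}, the runs of T8--T12 divide into stages $1,\ldots,n$
as in the proof of Lemma~\ref{lem:complete}. A failure of (1) would put $\bot$
into the run of T7, T8 or T9. A failure of (2) would make $z^j_{\ch p}$ a
violation in T10.

For (3), note that in T11 and T12 the port $z^{j+1}_{\ch q}$ occurs exactly
after the occurrences of $z^j_\gamma$. So it first occurs in stage
$\src_\gamma(j)$.

In T12, the port $z^{j+1}_\delta$ occurs in stage $i$ exactly when $i+1$ is a
$\delta$-source of $j+1$. The guard demands such an occurrence with
$i\le\src_\gamma(j)$. Hence $j+1$ has a $\delta$-source, and
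$\src_\delta(j+1)\le\src_\gamma(j)+1$.

In T11, the port $z^{j+1}_\delta$ occurs in stage $\src_\delta(j+1)$, before
all ports on $\ch q$ in that stage. The guard demands that $z^{j+1}_{\ch q}$
occur in an earlier stage. Hence $\src_\gamma(j)<\src_\delta(j+1)$.
\end{proof}

\begin{lemma}\label{lem:sound}
There is a tiling by $T$.
\end{lemma}

\begin{proof}
Cut the sequence of active cells into \emph{rows} after each right tile. The
tile $a_1$ is left, $a_n$ is right, and by $H$ the tile $a_{i+1}$ is left
exactly when $a_i$ is right. So in each row exactly the first tile is left and
exactly the last is right. Neighbouring edges within a row agree, and its
tiles agree on being bottom and on being top.

Let $j,\ldots,j+l$ be a row that is not bottom, and let $i=\src_{\ch v}(j)$. By
Lemma~\ref{lem:grid}(3), used with the two vertical channels in alternation,
$i+m$ is a source of $j+m$ for $0\le m\le l$. So $V(a_{i+m},a_{j+m})$ holds. In
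particular, $a_{i+m}$ is left exactly when $m=0$ and right exactly when $m=l$.
Thus $i,\ldots,i+l$ is an earlier row, and it fits below the given one along
edges that are not white.

The last row is top, since $a_n$ is final. Starting from it and passing
repeatedly to an earlier row in this way, we must arrive at a bottom row. The
rows visited form a tiling.
\end{proof}

\begin{theorem}\label{th:five}
Solvability is undecidable, and indeed $\Sigma^0_1$-complete, for interpolation
systems of order five whose right-hand sides are all $c$ or $f\,c$. Hence
fifth-order matching is undecidable. This remains true if solutions may not
contain constants, if there are further base types, or if conversion is
restricted to $\beta$.
\end{theorem}

\begin{proof}
Solvability is recursively enumerable. Given $T$, take the equations of the
tests in Figure~\ref{fig:tests}. If there is a tiling, then
Lemma~\ref{lem:complete} provides a solution without constants. This is also a
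solution modulo $\beta$, because a $\beta$-normal term of type $o$ over $c$,
$\bot$ and $f$ is already canonical.

Conversely, a solution in any of the stated senses is a solution modulo
$\beta\eta$. Replace each of its constants with result type $o$ by
$\lambda\bar y.\bot$, and normalize. The equations contain no constants, so
they still hold. No constant of another result type can remain, since every
head now has its arguments at types built from $o$. We thus have a candidate
that passes all the tests, and Lemma~\ref{lem:sound} yields a tiling.
Lemma~\ref{lem:tiling} completes the proof.
\end{proof}

\section{Comparisons with Related Work}\label{sec:comp}

\subsection{Decision Procedures up to Order Four}

The passage from matching to interpolation is due to Dowek, Padovani and
Schubert~\cite{Dow94,Pad00,Sch97}, and the use of truncated second-order values
is in the spirit of~\cite{Pad00,CJ97}. Splitting a set of equations by terms of
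a simple form follows Padovani's treatment of atomic right-hand
sides~\cite{Pad96}. The substitution in Lemma~\ref{lem:proper} is close to the
transformations that Stirling applies at order four~\cite{Sti05}. What we add
is a polynomial bound on the whole size of a solution that is independent of
the left-hand sides. This bound removes one exponential from the result
of~\cite{CJ97}.

\subsection{Stirling's Game-Theoretic Argument}

The main theorem of~\cite{Sti09} states that matching over one base type is
decidable at every order. It is derived from a computable bound on the size of
a smallest solution. After their parameters are abstracted, our systems are
matching problems in the sense of that paper. Theorem~\ref{th:five} therefore
contradicts it. More specifically, a candidate that passes our tests has at
least as many cells as a smallest tiling has tiles, so there is no computable
bound at order five. We do not claim to have located the faulty step in
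Stirling's proof. Our arguments use no result from that paper.

\subsection{Matching Modulo $\beta$}

Loader~\cite{Loa03} and Dudenhefner~\cite{Dud26} use some equations to restrict
the shape of a solution and others to check what it encodes. We borrow this
plan. Their restrictions depend on distinguishing a variable from its
$\eta$-expansion, which is impossible modulo $\beta\eta$. Ours come from
counting occurrences of $f$, from the guards, and from the bit. The guards
imitate a flag by restarting a computation, a technique known from the study
of sequential functionals~\cite{Lai07}.

\subsection{Reasoning about LF}

Southern~\cite{Sou21} also analyses arity typed canonical terms by their
heads, in contexts made of blocks. That work builds on canonical LF and
hereditary substitution~\cite{WCPW03}, and our traces can be seen as a
hereditary substitution carried out on words. Case analysis in Southern's proof
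system relies on covering sets of solutions to unification problems, which the
Adelfa system finds by pattern unification. By Theorem~\ref{th:five}, no
algorithm can tell in general whether such a set is empty, even when one side
of each equation is closed.

\section{Conclusion}\label{sec:concl}

We have shown that matching is NEXPTIME-complete at order four and undecidable
from order five onwards. Together with the earlier results, this determines the
complexity of matching modulo $\beta\eta$ at every order.

Some finer questions remain. Interpolation is decidable when all right-hand
sides are atomic~\cite{Pad96}, whereas our systems have $38$ right-hand sides
equal to $f\,c$, whatever the set of tiles. We do not know the least number
that gives undecidability. We have also not determined which individual types
of order five have a decidable matching problem. Finally,
Section~\ref{sec:four} works with $\eta$-long terms throughout, so it does not
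address matching modulo $\beta$ at order four.

\begin{thebibliography}{WCPW03}

\bibitem[CJ97]{CJ97} Hubert Comon and Yan Jurski. Higher-order matching and
tree automata. In \emph{Computer Science Logic (CSL '97)}, LNCS 1414. Springer.

\bibitem[Dow94]{Dow94} Gilles Dowek. Third order matching is decidable.
\emph{Annals of Pure and Applied Logic}, 69:135--155, 1994.

\bibitem[Dud26]{Dud26} Andrej Dudenhefner. Mechanized undecidability of
higher-order beta-matching (extended version). arXiv:2602.02091, 2026.

\bibitem[Hue76]{Hue76} G\'erard Huet. \emph{R\'esolution d'\'equations dans des
langages d'ordre $1,2,\ldots,\omega$}. Th\`ese d'\'Etat, Universit\'e Paris
VII, 1976.

\bibitem[Lai07]{Lai07} James Laird. On the expressiveness of affine programs
with non-local control: the elimination of nesting in SPCF.
\emph{Fundamenta Informaticae}, 77, 2007.

\bibitem[Loa03]{Loa03} Ralph Loader. Higher order $\beta$ matching is
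undecidable. \emph{Logic Journal of the IGPL}, 11(1):51--68, 2003.

\bibitem[Pad96]{Pad96} Vincent Padovani. Decidability of all minimal models. In
\emph{Types for Proofs and Programs}, LNCS 1158. Springer, 1996.

\bibitem[Pad00]{Pad00} Vincent Padovani. Decidability of fourth-order matching.
\emph{Mathematical Structures in Computer Science}, 10(3):361--372, 2000.

\bibitem[PR79]{PR79} Gary L. Peterson and John H. Reif. Multiple-person
alternation. In \emph{20th Symposium on Foundations of Computer Science}.
IEEE, 1979.

\bibitem[RTA]{RTA} The RTA list of open problems. Problem 94: Is higher-order
matching decidable?

\bibitem[Sch97]{Sch97} Aleksy Schubert. Linear interpolation for the
higher-order matching problem. In \emph{TAPSOFT '97}, LNCS 1214. Springer,
1997.

\bibitem[Sou21]{Sou21} Mary Southern. \emph{A Framework for Reasoning About LF
Specifications}. PhD thesis, University of Minnesota, 2021.

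\bibitem[Sta79]{Sta79} Richard Statman. The typed $\lambda$-calculus is not
elementary recursive. \emph{Theoretical Computer Science}, 9:73--81, 1979.

\bibitem[Sti05]{Sti05} Colin Stirling. Higher-order matching and games. In
\emph{Computer Science Logic}, LNCS 3634. Springer, 2005.

\bibitem[Sti09]{Sti09} Colin Stirling. Decidability of higher-order matching.
\emph{Logical Methods in Computer Science}, 5(3:2):1--52, 2009.

\bibitem[TLCA]{TLCA} The TLCA list of open problems. Problem 21: Is
higher-order matching decidable with many atoms? Submitted by Pawe{\l}
Urzyczyn, 2007.

\bibitem[WCPW03]{WCPW03} Kevin Watkins, Iliano Cervesato, Frank Pfenning, and
David Walker. A concurrent logical framework I: Judgments and properties.
Technical Report CMU-CS-02-101, Carnegie Mellon University, 2003.

\bibitem[Wie99]{Wie99} Tomasz Wierzbicki. Complexity of the higher order
matching. In \emph{Automated Deduction (CADE-16)}, LNCS 1632. Springer, 1999.

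\end{thebibliography}

\end{document}
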